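\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bu}{\mathbf u}
\newcommand{\bw}{\mathbf w}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\div}{\operatorname{div}}

\title[Double-covering minimizers]{On global minimality of the double-covering equilibria in planar elasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 {\it Mathematics Subject Classification.} 49K20, 74B20, 30C62.}

\begin{document}

\begin{abstract}
We prove that the singular double-covering equilibrium of Bauman, Owen and Phillips is the unique global minimizer of the neo-Hookean energy $\int \frac12|\na\bw|^2+H(\det\na\bw)$ for its boundary values, under a convexity condition on $H$ satisfied by the standard volumetric laws. This minimizer is $C^1$ but not $C^{1,\alpha}$, and its Jacobian vanishes at one point. The same argument proves the double-covering conjecture of incompressible elasticity: $Re^{2i\theta}/\sqrt2$ is the unique minimizer of the Dirichlet energy among area-preserving maps with its boundary values. The proof freezes the hydrostatic pressure on an auxiliary domain adapted to the competitor. Coverings of degree three or more are shown to be unstable.
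\end{abstract}

\maketitle

\section{Introduction}

Let the unit disc $B\subset\R^2=\C$, with polar coordinates $x=Re^{i\theta}$, be occupied by a compressible neo-Hookean material. A deformation $\bw:B\to\R^2$ stores the energy
\begin{equation}\label{energy}
E[\bw]:=\int_B L(\na\bw)\,dx,\qquad L(P):=\tfrac12|P|^2+H(\det P).
\end{equation}
The volumetric term is always assumed to satisfy
\begin{equation}\label{H0}
H\in C^\infty(0,\infty),\qquad H''>0,\qquad \lim_{t\to0}tH''(t)=\infty .
\end{equation}
For an integer $N\geq2$ and $\lambda>0$, we consider the deformations that wrap $\pa B$ around a circle $N$ times:
$$
\A_{N,\lambda}:=\{\bw\in W^{1,2}(B,\R^2):\ \det\na\bw>0\ \text{a.e.},\ \ \bw=\lambda e^{iN\theta}\ \text{on }\pa B\}.
$$
For an incompressible material we put $H=0$ and use instead
$$
\A_N:=\{\bw\in\A_{N,1/\sqrt N}:\ \det\na\bw=1\ \text{a.e.}\}.
$$
Ball's theory \cite{Ba1} provides minimizers in $\A_N$, and in $\A_{N,\lambda}$ when $H(0+)=\infty$. Both problems have an {\it equivariant} solution $\bu=\rho(R)e^{iN\theta}$ of the Euler-Lagrange system
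\begin{equation}\label{el}
\div\left[\na\bu-p\,\cof\na\bu\right]=0 .
\end{equation}
In the compressible case the pressure is $p=-H'(\det\na\bu)$. In the incompressible case the solution is the {\it $N$-covering map}
\begin{equation}\label{uN}
\bu_N:=\frac{R}{\sqrt N}\,e^{iN\theta},\qquad p=-\Big(N-\frac1N\Big)\log R .
\end{equation}

We say that $H$ satisfies {\it condition} (H) at $d>0$ if, for all $t>0$,
\begin{equation}\tag{H}
H(t)-H(d)-H'(d)(t-d)\ \geq\ \min\Big\{\frac23H''(d),\frac1d\Big\}\,\Xi(t,d),
\end{equation}
where $\Xi(t,d):=\frac12(t-d)^2-\frac12\left(t-\frac54d\right)_+^2$. By Lemma \ref{examples}, it holds at every $d$ for the standard law
$$
H(t)=-c_1\log t+c_2(t-1)^2,\qquad c_1>0,\ c_2\geq0.
$$
More generally, it holds for all positive combinations of $-\log t$, $t\log t$, $t^{-s}$ ($0<s\leq3$) and $t^r$ ($1<r\leq3$), and for every $H$ with $tH''\geq5/4$.
\medskip

The double coverings, $N=2$, are the model examples of singular equilibria in planar elasticity. The compressible one dates from 1991, but its minimality has been known only within a restricted class of competitors. The minimality of $\bu_2$ is the {\it double-covering conjecture}. Our results are the following.
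\medskip

\begin{enumerate}
\item[({\bf I})] A sharp lower bound for a quadratic free energy, built from the pressure of the double covering and defined on pairs of maps. (Theorem \ref{free})
\medskip
\item[({\bf II})] The compressible double covering is the unique minimizer in $\A_{2,\lambda}$ whenever (H) holds on $(0,4\lambda^2]$. For every $H$ satisfying (\ref{H0}), it is the unique minimizer on small discs around its singular point. (Theorem \ref{comp})
\medskip
\item[({\bf III})] The map $\bu_2$ is the unique minimizer of the Dirichlet energy in $\A_2$. It also minimizes every convex nondecreasing function of the sum of the principal stretches. (Theorem \ref{inc})
\medskip
\item[({\bf IV})] For $N\geq3$ the equivariant equilibria, compressible or not, are unstable in every neighbourhood of the origin. (Theorem \ref{unstable})
\medskip
\end{enumerate}

Bauman, Owen and Phillips \cite{BOP} proved, under growth conditions on $H$, that $C^{1,\alpha}$ equilibria of (\ref{energy}) have positive Jacobian. They also constructed the double covering, which is $C^1$ and whose Jacobian vanishes at the origin. Bevan and Yan \cite{BY} showed that it is the unique minimizer in a subclass of the admissible maps. The result ({\bf II}) allows all admissible maps. Thus the failure of $C^{1,\alpha}$ regularity found in \cite{BOP} occurs for a unique global minimizer of the usual neo-Hookean energy. We refer to Ball \cite{Ba2} for the surrounding questions, and to Guerra and Tione \cite{GT} for a recent singular minimizer of a smooth strongly polyconvex planar functional. Our boundary values are not injective, so nothing is claimed about injective minimizers. We do not know whether (H) can be dropped for large $\lambda$.
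\medskip

Bevan \cite{Be} studied the conjecture for $\bu_2$. He identified the logarithmic pressure and proved minimality under restrictions on the Fourier decomposition of the competitor. Minimality criteria which limit the size of the pressure or of its gradient are given in \cite{DB}, \cite{BKV1}, \cite{BKV2}. The work closest to ({\bf III}) is in geometry: Gaia, Li and Orriols \cite{GLO} have just proved that the stable cones of Schoen and Wolfson \cite{SW} minimize area among Lagrangian discs. We observe in Remark \ref{cone} that the graph of $\bu_2$ is one of these cones. With this observation, the inequality in ({\bf III}) can also be deduced from their theorem. This is not so for ({\bf II}), where the competitors are not Lagrangian and the solution is not a cone. Our proofs do not use \cite{GLO}.
\medskip

Like Chaudhuri and Karakhanyan \cite{CK}, we use the pressure as a multiplier. They recover the pressure from the stress on the deformed domain, carry it back to the reference domain, and freeze it there in the free energy $L(P)-p(x)\det P$. Where $p$ has small oscillation, this free energy is convex up to a null Lagrangian. For the double covering the pressure is unbounded, and the frozen free energy is unbounded below on the first Fourier mode; see (\ref{Q}).

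Our main idea is to freeze the pressure on a {\it third} domain, which depends on the competitor $\bw$. We write $\bw=U\circ V^{-1}$, where $V$ is a quasiconformal map of $B$ obtained from a quasilinear Beltrami equation. Then $E[\bw]$ dominates a quadratic form in the pair $(U,V)$. Two Fourier modes of this form are critical, and one choice of the Beltrami coefficient makes both of their Riccati equations exactly solvable. The remaining boundary term is controlled because $V$ is monotone on $\pa B$. The passage to a quadratic form is modelled on Morrey's $\varepsilon$-conformal parametrization \cite{Mo}, and the normalization of $V$ on that of Douady and Earle \cite{DE}. A quadratic functional with a logarithmic multiplier was used for Lagrangian surfaces by Gaia, Orriols and Rivi\`ere \cite{GOR}.
\medskip

Section 2 constructs the equilibria. Sections 3, 4, 5 and 6 contain the proofs of ({\bf I}), ({\bf II}), ({\bf III}) and ({\bf IV}), in this order. We write $\tau:=\log R$, and a dot stands for $d/d\tau$. The letter $C$ denotes positive constants which depend only on $H$, $N$ and $\lambda$.

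\section{Equivariant equilibria and their hydrostatic pressure}

For $\bu=\rho(R)e^{iN\theta}$ we denote the principal stretches, their product and their ratio by
$$
a:=\rho'(R),\qquad b:=\frac{N\rho}{R},\qquad d:=ab,\qquad \sigma:=\frac ab .
$$
We have $\Delta\bu=R^{-1}(\dot a+a-Nb)e^{iN\theta}$, and $\cof\na\bu$ sends $e^{i\theta}$ to $be^{iN\theta}$. Hence, for a radial pressure $p$, the system (\ref{el}) in $B\setminus\{0\}$ and the definition of $b$ give
\begin{equation}\label{ode}
\dot a=Nb-a+b\dot p,\qquad \dot b=Na-b .
\end{equation}
For $N=2$ the next solution goes back to \cite{BOP}. We include a short construction, which yields the properties that we need.

\begin{theorem}\label{radial}
Let $H$ satisfy (\ref{H0}), and let $N\geq2$, $\lambda>0$. There is an equivariant $\bu\in\A_{N,\lambda}$ of finite energy, smooth away from the origin, which solves (\ref{ode}) with $p=-H'(d)$. It satisfies
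$$
\frac1N\leq\sigma\leq1,\qquad 0<d\leq N^2\lambda^2\qquad\text{for }0<R\leq1.
$$
As $R\to0$ we have $d\to0$, $\sigma\to1/N$ and $\dot p\to-(N-1/N)$. Moreover $\bu\in C^1(\overline B)$, $\na\bu(0)=0$, and $\bu\notin C^{1,\alpha}$ for every $\alpha>0$.
\end{theorem}

\noindent{\bf Proof.} Put $\kappa:=dH''(d)$, so that $\dot p=-\kappa\dot d/d$. Since $d=\sigma b^2$, the system (\ref{ode}) is equivalent to
\begin{equation}\label{ode2}
\frac{\dot d}{d}=\frac{N-2\sigma+N\sigma^2}{\sigma+\kappa},\qquad
\frac{\dot\sigma}{\sigma}=\frac{\dot d}{d}-2(N\sigma-1).
\end{equation}
Taking $\ell=\log d$ as the independent variable, we obtain the scalar equation
$$
\sigma_\ell=\sigma-\frac{2\sigma(N\sigma-1)(\sigma+\kappa)}{N-2\sigma+N\sigma^2}.
$$
Its right side is positive at $\sigma=1/N$ and equals $-\kappa<0$ at $\sigma=1$. So the solution with $\sigma(-j)=1$ stays in $[1/N,1]$ for $\ell\geq-j$. A subsequence of these solutions converges, as $j\to\infty$, to a solution $\sigma:\R\to[1/N,1]$.

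The first equation in (\ref{ode2}) defines $\tau(\ell)$ up to a constant, and $\tau_\ell\geq 1/(2N^2)$. Thus $\tau$ is a diffeomorphism of $\R$. The function $b:=\sqrt{d/\sigma}$ takes all positive values, and we fix the constant so that $b=N\lambda$ at $\tau=0$. Since $\dot b=(N\sigma-1)b$, the function $\rho:=Rb/N$ satisfies $\rho'=\sigma b$, and we have a solution of (\ref{ode}). Its Jacobian $d$ increases with $R$, tends to $0$ at the origin, and is at most $N^2\lambda^2$ at $R=1$.

By (\ref{H0}), $\kappa\to\infty$ and therefore $\dot d/d\to0$ as $\tau\to-\infty$. Fix $\delta>0$. If $\sigma\geq1/N+\delta$ at a sufficiently negative $\tau$, then by (\ref{ode2}) $\sigma$ grows at a definite rate as $\tau$ decreases, which contradicts $\sigma\leq1$. Hence $\sigma\to1/N$, and the limit of $\dot p$ follows from (\ref{ode2}). In particular $|p|\leq C(1+|\tau|)$. By convexity $|H(d)|\leq C(1+|\tau|)$, so the energy is finite.

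Finally $2d\leq|\na\bu|^2\leq2Nd$, and $\log d=o(|\log R|)$. This gives the last three assertions. \qed
\bigskip

In the rest of this section and in Sections 3--5, $N=2$. The map $\bu$ is either the solution of Theorem \ref{radial}, or $\bu_2$ with the pressure (\ref{uN}). In the second case $\lambda=1/\sqrt2$, $d=1$, $\sigma=1/2$ and $H=0$. The radial components of the Cauchy stress and of the energy-momentum tensor are
$$
T:=\sigma-p,\qquad \Sigma:=\tfrac12(b^2-a^2)+H(d)+pd .
$$
In both cases the derivative of $H(d)+pd$ is $\dot p\,d$. Therefore (\ref{ode}) yields
\begin{equation}\label{stress}
\dot T=2(1-\sigma^2),\qquad \dot\Sigma=-b^2(1-\sigma^2).
\end{equation}
The first identity is the radial form of the equation which determines the pressure on the deformed domain in \cite{CK}. The second is its counterpart on the reference domain. We define two more functions of $R$ by
\begin{equation}\label{omega}
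\omega:=\frac{-\dot p}{(1+\sigma)^2},\qquad k:=\frac{\omega}{(1-\omega)b^2}.
\end{equation}
The first identity in (\ref{stress}) then reads
\begin{equation}\label{sigmadot}
\dot\sigma=2(1-\sigma^2)-\omega(1+\sigma)^2 .
\end{equation}

\begin{lemma}\label{coeff}
We have $1/C\leq\omega\leq2/3$, $kb^2\leq2$ and $1/k\leq C$. In the incompressible case $k=1$. In the compressible case
\begin{equation}\label{kbound}
k<\min\Big\{\frac23H''(d),\frac1d\Big\}.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} For $\bu_2$ we have $\omega=2/3$ and $b^2=2$, which gives everything. In the compressible case (\ref{ode2}) shows that
$$
\omega=\frac{\gamma\kappa}{\sigma+\kappa},\qquad \gamma:=\frac{2(1-\sigma+\sigma^2)}{(1+\sigma)^2}.
$$
Since $(2\sigma-1)(\sigma-1)\leq0$, we have $\gamma\leq1/(1+\sigma)\leq2/3$. Both $\gamma$ and $\kappa$ are bounded away from zero. This proves the bounds on $\omega$, and hence those on $kb^2$ and $1/k$. Finally
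$$
\frac1{kd}=\frac{1-\omega}{\omega\sigma}=\frac1{\gamma\kappa}+\frac{1-\gamma}{\gamma\sigma}\geq\frac3{2\kappa}+1,
$$
which implies (\ref{kbound}). \qed

\section{A lower bound for the free energy of a pair of maps}

We regard a map $g\in W^{1,2}(B,\C)$ as a function of $(\tau,\theta)\in(-\infty,0)\times\R/2\pi\mathbb Z$, and write
$$
g=\sum_{n\in\mathbb Z}g_n(\tau)e^{in\theta},\qquad J_g:={\rm Im}(\overline{g_\tau}\,g_\theta).
$$
The Dirichlet integral is conformally invariant, so $g_n\in W^{1,2}(-\infty,0)$ for $n\neq0$. The {\it free energy} of a pair $(U,V)$ is $\F[U,V]:=\iint\Lambda\,d\tau\,d\theta$, where
\begin{equation}\label{Lambda}
\begin{aligned}
\Lambda:={}&\frac{|U_\tau+i\sigma U_\theta|^2}{2(1-\omega)}+\frac{b^2|V_\tau+iV_\theta|^2}{2\omega}\\
&+\frac{1-\sigma^2}2\left(|U_\theta|^2-b^2|V_\theta|^2\right)+TJ_U+\Sigma J_V .
\end{aligned}
\end{equation}
For $(U,V)=(\bu,\id)$ the first three terms vanish, and $\Lambda=(Td+\Sigma)R^2=L(\na\bu)R^2$. Thus
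\begin{equation}\label{tight}
\F[\bu,\id]=E[\bu].
\end{equation}

We call $V$ a {\it balanced map} if it is an orientation-preserving homeomorphism of $\overline B$, quasiconformal in $B$, with $\int_0^{2\pi}V(e^{i\theta})\,d\theta=0$. Composition with a quasiconformal homeomorphism of $B$ preserves $W^{1,2}(B)$ and $W^{1,2}_0(B)$, and the chain rule and the change of variables formula hold; see \cite{AIM}.

\begin{theorem}\label{free}
Let $\bw\in\A_{2,\lambda}$ and let $V$ be a balanced map. Then
$$
\F[\bw\circ V,V]\geq E[\bu].
$$
If equality holds, then $V$ is a rotation and $\bw=\bu$.
\end{theorem}

\noindent{\bf Proof of Theorem \ref{free}.} Put $U:=\bw\circ V$ and $f(\theta):=V(e^{i\theta})$. Then $J_U,J_V\geq0$, and $U=\lambda f^2$ on $\pa B$. We separate the Fourier modes, reduce each of them to a boundary term, and then sum the boundary terms.
\medskip

\noindent{\bf Step 1: Separation of the modes.} For $g=U$ or $g=V$, the area formula gives
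$$
A_g(\tau):=\int_{|x|<e^\tau}\det\na g\,dx=\pi\sum_n n|g_n(\tau)|^2 .
$$
Since $|n|\leq n^2$, the function $A_g$ is integrable on $(-\infty,0)$. As $J_g\geq0$, Fubini's theorem shows that $|\tau|J_g$ is integrable, and that for every Lipschitz function $c(\tau)$,
\begin{equation}\label{parts}
\iint c\,J_g\,d\tau\,d\theta=c(0)A_g(0)-\int_{-\infty}^0\dot c\,A_g\,d\tau .
\end{equation}
By (\ref{stress}), $T$ and $\Sigma$ are Lipschitz in $\tau$. In particular each term of (\ref{Lambda}) is integrable. The numbers $A_V(0)=\pi$ and $A_U(0)=\int_B\det\na\bw=2\pi\lambda^2$ do not depend on the pair. Using (\ref{stress}), (\ref{parts}) and Parseval's identity, we find
\begin{equation}\label{split}
\F[U,V]=E[\bu]+\pi\sum_n(\mathcal U_n+\mathcal V_n),
\end{equation}
where
\begin{align*}
\mathcal U_n&:=\int_{-\infty}^0\Big(\frac{|\dot U_n-n\sigma U_n|^2}{1-\omega}+n(n-2)(1-\sigma^2)|U_n|^2\Big)d\tau,\\
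\mathcal V_n&:=\int_{-\infty}^0b^2\Big(\frac{|\dot V_n-nV_n|^2}{\omega}-n(n-1)(1-\sigma^2)|V_n|^2\Big)d\tau .
\end{align*}
The constant in (\ref{split}) is identified by (\ref{tight}), because all $\mathcal U_n$ and $\mathcal V_n$ vanish for the pair $(\bu,\id)$. Clearly $\mathcal V_0\geq0$, and $\mathcal U_n\geq0$ for $n\neq1$.
\medskip

\noindent{\bf Step 2: The two critical modes.} Let $c,m,\beta$ be bounded real functions with $\inf c>0$, and let $y$ be a bounded Lipschitz function. For $g\in W^{1,2}(-\infty,0)$, integrating the derivative of $y|g|^2$ gives
\begin{equation}\label{riccati}
\begin{aligned}
\int_{-\infty}^0\Big(\frac{|\dot g-mg|^2}{c}-\beta|g|^2\Big)
={}&\int_{-\infty}^0\Big(\frac{|\dot g-(m-cy)g|^2}{c}+Z|g|^2\Big)\\
&-y(0)|g(0)|^2,
\end{aligned}
\end{equation}
with $Z:=\dot y+2my-cy^2-\beta$.

For $\mathcal U_1$ we have $g=U_1$, $c=1-\omega$, $m=\sigma$ and $\beta=1-\sigma^2$. We choose $y=1+\sigma$. By (\ref{sigmadot}),
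$$
Z=\dot\sigma+2\sigma(1+\sigma)-(1-\omega)(1+\sigma)^2-(1-\sigma^2)=0 .
$$

For $\mathcal V_n$, $n\neq0$, we take $g=bV_n$. Since $\dot b=(2\sigma-1)b$, we have
$$
c=\omega,\qquad m=n-1+2\sigma,\qquad \beta=n(n-1)(1-\sigma^2).
$$
For $n=-1$ we choose $y_{-1}:=-(1+\sigma)$. Again by (\ref{sigmadot}),
$$
Z=-\dot\sigma+4(1-\sigma^2)-\omega(1+\sigma)^2-2(1-\sigma^2)=0 .
$$
These two cancellations are the reason for the definition (\ref{omega}).
\medskip

\noindent{\bf Step 3: The other modes of $V$.} Recall that $\sigma\geq1/2$ and $\omega\leq2/3$. For $n\geq1$ we choose $y_n:=(n-1)/2$, and obtain
$$
Z=(n-1)\Big[(n-1)\Big(\sigma^2-\frac\omega4\Big)+\sigma^2+2\sigma-1\Big]\geq0 .
$$
For $n=-j$ with $j\geq2$ we choose $y_n:=-(j+1)$, and obtain
\begin{align*}
\frac Z{j+1}&=2(j+1-2\sigma)-\omega(j+1)-j(1-\sigma^2)\\
&\geq j\Big(\frac13+\sigma^2\Big)+\frac43-4\sigma\ \geq\ 2(1-\sigma)^2\geq0 .
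\end{align*}
\smallskip

\noindent{\bf Step 4: The boundary terms.} Let $s\in[1/2,1]$ be the value of $\sigma$ on $\pa B$. There $b=2\lambda$, $V_n=f_n$ and $U_1=\lambda(f^2)_1$. Since $V$ is balanced, $f_0=0$. The preceding steps give
\begin{equation}\label{sum}
\sum_n(\mathcal U_n+\mathcal V_n)\geq4\lambda^2\Big(\Gamma-\frac{1+s}4\,|(f^2)_1|^2\Big),
\end{equation}
where $\Gamma:=-\sum_{n\neq0}y_n(0)|f_n|^2$. From $|f|=1$ and $A_V(0)=\pi$ we get
\begin{equation}\label{degree}
\sum_n(n-1)|f_n|^2=0 .
\end{equation}
Adding one half of (\ref{degree}) to $\Gamma$ removes the positive modes:
$$
\Gamma=s|f_{-1}|^2+\sum_{j\geq2}\frac{j+1}2|f_{-j}|^2 .
$$

The map $f$ is a homeomorphism of the circle, so its total variation is $2\pi$. Integration by parts gives $|f_n|\leq1/|n|$. Using $f_0=0$ once more,
$$
\frac12|(f^2)_1|=\Big|\sum_{j\geq1}f_{-j}f_{j+1}\Big|\leq\sum_{j\geq1}\frac{|f_{-j}|}{j+1}.
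$$
By the Cauchy-Schwarz inequality,
$$
\frac14|(f^2)_1|^2\leq\Big(\frac1{4s}+c_*\Big)\Gamma,\qquad
c_*:=\sum_{n\geq3}\frac2{n^3}<\sum_{n\geq3}\frac2{n^3-n}=\frac16 .
$$
The inequality $(1+s)\left(\frac1{4s}+\frac16\right)\leq1$ is equivalent to $(2s-1)(s-3)\leq0$, which is true. Hence the right side of (\ref{sum}) is at least $4\lambda^2(\frac16-c_*)\Gamma\geq0$. With (\ref{split}), this proves the inequality.
\medskip

\noindent{\bf Step 5: The case of equality.} If equality holds, then $\Gamma=0$. By (\ref{degree}), $f=f_1e^{i\theta}$ with $|f_1|=1$. Moreover, all the squares discarded in (\ref{sum}) vanish. So each $U_n$ and each $V_n$ solves a homogeneous linear equation of first order. All of them vanish at $\tau=0$, and hence identically, except $U_2$ and $V_1$. These two satisfy $\dot U_2=2\sigma U_2$ and $\dot V_1=V_1$. Since $\dot\rho=2\sigma\rho$, we conclude that $V(x)=f_1x$ and $U=f_1^2\bu=\bu\circ V$. Thus $\bw=\bu$. \qed

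\section{Change of the reference domain and compressible minimizers}

We now compare the free energy with the elastic energy, and obtain the main result.

\begin{theorem}\label{comp}
Let $H$ satisfy (\ref{H0}), let $\lambda>0$, and let $\bu$ be the solution of Theorem \ref{radial} with $N=2$.
\begin{enumerate}
\item[(i)] If {\rm (H)} holds at every $d\in(0,4\lambda^2]$, then
$$
E[\bw]>E[\bu]\qquad\text{for all }\ \bw\in\A_{2,\lambda},\ \bw\neq\bu .
$$
\item[(ii)] Without assuming {\rm (H)}, for all small $r>0$ the map $\bu$ is the unique minimizer of the energy on $\{|x|<r\}$, among $W^{1,2}$ maps with a.e.\ positive Jacobian and the same boundary values.
\end{enumerate}
\end{theorem}

\begin{remark}
In case (i) the map $\bu$ is in particular the minimizer among equivariant maps, which is the solution considered in \cite{BOP} and \cite{BY}. By Theorem \ref{radial}, its pressure is asymptotic to $\frac32\log(1/R)$ at the origin, whatever $H$ is.
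\end{remark}

We first give the two criteria for (H) used in the introduction.

\begin{lemma}\label{examples}
Condition {\rm (H)} holds at $d$ in each of the following cases:
\begin{enumerate}
\item[(a)] $-5H''(t)\leq tH'''(t)\leq H''(t)$ for all $t>0$;
\item[(b)] $tH''(t)\geq5/4$ for $0<t\leq5d/4$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} The left side of (H) is
$$
D(t,d):=\int_d^t(t-r)H''(r)\,dr .
$$
The function $\Xi$ is the same integral with $H''$ replaced by the indicator function of $(0,5d/4)$. In case (b) we have $H''\geq1/d$ on this interval, and (H) follows.

In case (a) we show that $D\geq\frac23H''(d)\,\Xi$. By scaling we may take $d=1$ and $H''(1)=1$. Then $H''(r)\geq r$ for $r\leq1$, and $H''(r)\geq r^{-5}$ for $r\geq1$. For $t\leq1$ this gives
$$
D\geq\tfrac16(1-t)^2(2+t)\geq\tfrac13(1-t)^2=\tfrac23\Xi.
$$
For $t\geq1$ it gives
$$
12D\geq t^{-3}+3t-4=(t-1)^2\left(3t^{-1}+2t^{-2}+t^{-3}\right).
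$$
If $t\leq5/4$, the last factor exceeds $4$, so $12D\geq8\Xi$. If $t\geq5/4$, then $8\Xi=2t-9/4$, and it suffices to note that $t+t^{-3}\geq4\cdot3^{-3/4}>7/4$. \qed
\bigskip

To construct the new reference domain we use two classical results; see \cite{Ah}, \cite{AIM} for the first and \cite[Chapter 3]{Du} for the second.

\begin{theorem}\label{classical}
{\rm (a) (Measurable Riemann mapping theorem.)} Let $0\leq\delta<1$. For each measurable $\nu:B\to\C$ with $|\nu|\leq\delta$ there is a unique homeomorphism $h^\nu$ of $\overline B$, quasiconformal in $B$, with Beltrami coefficient $\nu$ and fixing $0$ and $1$. These maps form a compact family for uniform convergence. If $\nu_j\to\nu$ a.e., then $h^{\nu_j}\to h^\nu$ uniformly.

{\rm (b) (Rad\'o-Kneser-Choquet.)} The harmonic extension of a homeomorphism of $\pa B$ is a homeomorphism of $\overline B$.
\end{theorem}

For a matrix $P$ with $\det P>0$, let $K(P)\geq1$ be the ratio of its singular values. With all coefficients evaluated at $R\in(0,1]$, we define
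\begin{align*}
G&:=Id+kP^tP, & S&:=\sqrt{\det G}=\sqrt{1+k|P|^2+k^2(\det P)^2},\\
e&:=\Sigma-b^2-\frac1k, & S_0&:=\sqrt{(1+ka^2)(1+kb^2)},
\end{align*}
and
\begin{equation}\label{Lstar}
L_*(R,P):=\frac{S_0S}{k}-(p+kd)\det P+e .
\end{equation}
The next lemma holds in both the compressible and the incompressible case.

\begin{lemma}\label{gauge}
{\bf Change of the reference domain.} Let $\bw\in\A_{2,\lambda}$ and $M\geq1$. There is a balanced map $V$ such that
\begin{equation}\label{gaugeineq}
\begin{aligned}
\F[\bw\circ V,V]\leq{}&\int_BL_*\big(|V^{-1}(x)|,\na\bw(x)\big)\,dx\\
&+C\int_{\{K(\na\bw)>M\}}\big(1+|\na\bw|^2\big)\,dx .
\end{aligned}
\end{equation}
\end{lemma}

\noindent{\bf Proof.} {\bf Step 1: Construction of $V$.} Define $\chi(Re^{i\theta}):=e^{\xi(\tau)+i\theta}$ by
$$
\dot\xi=\sqrt{\frac{1+ka^2}{1+kb^2}},\qquad \xi(0)=0 .
$$
As $1/2\leq\dot\xi\leq1$, the map $\chi$ is a quasiconformal homeomorphism of $\overline B$. It is the identity on $\pa B$.

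Let $\mu(x,R)$ be the Beltrami coefficient of the linear map $G^{1/2}$, formed with $P=\na\bw(x)$ and $k=k(R)$. Put $\delta:=(M-1)/(M+1)$, and let $\mu_M$ be the nearest point to $\mu$ in the closed disc of radius $\delta$. It is measurable in $x$ and continuous in $R\in(0,1]$.

The set $\mathcal M$ of measurable $\nu$ with $|\nu|\leq\delta$ is closed and convex in $L^2(B)$. For $\nu\in\mathcal M$, the harmonic extension of $(h^\nu)^{-1}|_{\pa B}$ has exactly one zero $\zeta_\nu\in B$, by Theorem \ref{classical}(b). We set
$$
V^\nu:=(h^\nu)^{-1}\circ m_\nu\circ\chi,\qquad m_\nu(\zeta):=\frac{\zeta+\zeta_\nu}{1+\overline{\zeta_\nu}\,\zeta}.
$$
By the mean value property, $V^\nu$ is balanced. Define $\mathcal T:\mathcal M\to\mathcal M$ by
$$
(\mathcal T\nu)(x):=\mu_M\big(x,|(V^\nu)^{-1}(x)|\big).
$$

Suppose that $h^{\nu_j}\to h^\nu$ uniformly. Then the inverses and the harmonic extensions of their boundary values converge uniformly. By uniqueness of the zero, $\zeta_{\nu_j}\to\zeta_\nu$. Hence $(V^{\nu_j})^{-1}\to(V^\nu)^{-1}$ uniformly. The limit vanishes at one point only, so $\mathcal T\nu_j\to\mathcal T\nu$ a.e.\ and in $L^2$. Together with Theorem \ref{classical}(a), this shows that $\mathcal T$ is continuous and has relatively compact image. Schauder's theorem provides a fixed point $\nu$, and we take $V:=V^\nu$.
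\medskip

\noindent{\bf Step 2: The estimate.} By (\ref{omega}),
$$
\frac1{1-\omega}=1+kb^2,\qquad \frac{b^2}\omega=\frac{1+kb^2}k .
$$
Expanding the squares in (\ref{Lambda}), we obtain $\Lambda=\Lambda_0-(p+kd)J_U+eJ_V$, where
$$
\Lambda_0:=\frac{1+kb^2}{2k}\big(|V_\tau|^2+k|U_\tau|^2\big)+\frac{1+ka^2}{2k}\big(|V_\theta|^2+k|U_\theta|^2\big).
$$
Let $U=\bw\circ V$. Under the change of variables $x=V(Re^{i\theta})$, the two Jacobian terms become the last two terms of (\ref{Lstar}), with $R=|V^{-1}(x)|$ and $P=\na\bw(x)$.

Let $\psi:=\chi\circ V^{-1}$. By Step 1, its Beltrami coefficient is $\mu_M(x,R)$. In the coordinates $(\xi,\theta)$, which are conformal on the target of $\psi$, we have
\begin{align*}
\Lambda_0\,d\tau\,d\theta&=\frac{S_0}{2k}\big(|G^{1/2}V_\xi|^2+|G^{1/2}V_\theta|^2\big)\,d\xi\,d\theta\\
&=\frac{S_0S}{k}\cdot\frac{K_*+K_*^{-1}}2\,dx,
\end{align*}
where $K_*:=K\big(G^{1/2}(\na\psi)^{-1}\big)$. Since $\mu_M$ is a nonnegative multiple of $\mu$,
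$$
K_*=\max\{1,K(G^{1/2})/M\}.
$$
Now $K(G^{1/2})\leq K(P)$, so $K_*=1$ wherever $K(P)\leq M$. At the remaining points $SK_*$ is at most the largest eigenvalue of $G$. Lemma \ref{coeff} then gives
$$
\frac{S_0S}{k}K_*\leq\frac3k\big(1+k|P|^2\big)\leq C\big(1+|P|^2\big).
$$
This proves (\ref{gaugeineq}). \qed
\bigskip

\noindent{\bf Proof of Theorem \ref{comp}.} Assume the hypothesis of (i). Put $\mathcal R(R,P):=L(P)-L_*(R,P)$ and $t:=\det P$. From $k|P|^2=S^2-1-k^2t^2$ and $S_0^2=1+k(a^2+b^2)+k^2d^2$ we obtain the identity
\begin{equation}\label{remainder}
\mathcal R=D(t,d)-\frac k2(t-d)^2+\frac{(S-S_0)^2}{2k}.
\end{equation}
Since $|P|^2\geq2t$, we have $S\geq1+kt$. Since $1/2\leq\sigma\leq1$, we have
$$
S_0\leq1+\frac k2(a^2+b^2)\leq1+\frac54kd .
$$
Thus $S-S_0\geq k(t-\frac54d)$. By (H) and (\ref{kbound}),
\begin{equation}\label{positive}
\mathcal R\geq D(t,d)-k\,\Xi(t,d)\geq0,
\end{equation}
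and the last inequality is strict unless $t=d$.

Let $\bw\in\A_{2,\lambda}$ have finite energy, and let $V_M$ be the map given by Lemma \ref{gauge}. By Theorem \ref{free},
\begin{equation}\label{chain}
\begin{aligned}
E[\bu]\leq\F[\bw\circ V_M,V_M]\leq{}&E[\bw]-\int_B\mathcal R\big(|V_M^{-1}|,\na\bw\big)\,dx\\
&+C\int_{\{K(\na\bw)>M\}}\big(1+|\na\bw|^2\big)\,dx .
\end{aligned}
\end{equation}
The last integral tends to zero as $M\to\infty$, because $K(\na\bw)<\infty$ a.e. Hence $E[\bu]\leq E[\bw]$.

Suppose that $E[\bw]=E[\bu]$. By (\ref{chain}) and (\ref{positive}),
$$
\inf_{0<R\leq1}\mathcal R\big(R,\na\bw(x)\big)=0\qquad\text{for a.e. }x .
$$
For fixed $P$, the function $\mathcal R(\cdot,P)$ is continuous on $(0,1]$. It tends to $\infty$ as $R\to0$. Indeed, then $d\to0$, so $D(t,d)\to\infty$ by (\ref{H0}), while $k\,\Xi\leq\Xi/d\leq t/4$ for small $d$. Therefore the infimum is attained at some $R$.

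At this radius $t=d$ by (\ref{positive}), and then $S=S_0$ by (\ref{remainder}). So the singular values of $\na\bw(x)$ are $a(R)$ and $b(R)$, and $K(\na\bw)\leq2$ a.e. We now use (\ref{chain}) with $M=2$. The last integral is zero, so equality holds in Theorem \ref{free}. Thus $\bw=\bu$, which proves (i).

For (ii), observe that $\bu(rx)/r$ is a solution as in Theorem \ref{radial}, with $\lambda$ replaced by $\rho(r)/r$. This number tends to zero with $r$. By (\ref{H0}) and Lemma \ref{examples}(b), condition (H) holds at all small $d$. Hence (i) applies to the rescaled map when $r$ is small. \qed

\section{Global minimality of the area-preserving double covering}

If $\det P=1$, the sum of the singular values of $P$ is $\sqrt{2+|P|^2}$. For $\na\bu_2$ it equals $3/\sqrt2$ at every point other than the origin.

\begin{theorem}\label{inc}
Let $\Phi:[2,\infty)\to\R$ be convex and nondecreasing. Then for all $\bw\in\A_2$,
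\begin{equation}\label{Phi}
\int_B\Phi\Big(\sqrt{2+|\na\bw|^2}\Big)\,dx\ \geq\ \pi\,\Phi\Big(\frac3{\sqrt2}\Big),
\end{equation}
with equality for $\bw=\bu_2$. If $\Phi$ is strictly convex, equality holds only for $\bu_2$. In particular,
$$
\int_B|\na\bw|^2dx>\frac{5\pi}2=\int_B|\na\bu_2|^2dx\qquad\text{for all }\ \bw\in\A_2,\ \bw\neq\bu_2 .
$$
\end{theorem}

\noindent{\bf Proof.} Here $k=d=1$, $S_0=3/\sqrt2$ and $e=p-9/4$. When $\det P=1$ the pressure cancels in (\ref{Lstar}), and
$$
S=\sqrt{2+|P|^2},\qquad L_*(R,P)=\frac54+S_0(S-S_0).
$$
Also $E[\bu_2]=5\pi/4$. We combine Theorem \ref{free} with Lemma \ref{gauge} and let $M\to\infty$. This gives
\begin{equation}\label{area}
\int_B\sqrt{2+|\na\bw|^2}\,dx\geq\pi S_0 .
\end{equation}
The function $\Phi$ has a supporting line of nonnegative slope at $S_0$, so (\ref{Phi}) follows.

If $\Phi$ is strictly convex, equality in (\ref{Phi}) forces $S=S_0$, that is $K(\na\bw)=2$, almost everywhere. Lemma \ref{gauge} with $M=2$ then gives $\F[\bw\circ V,V]\leq E[\bu_2]$, and $\bw=\bu_2$ by Theorem \ref{free}. The last assertion is the case $\Phi(S)=S^2-2$. \qed

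\begin{remark}
The theorem covers the incompressible Mooney-Rivlin energy in plane strain. It also covers the Ogden energies $v_1^\alpha+v_2^\alpha$, $\alpha\geq1$, where $v_1,v_2$ are the principal stretches. The minimizer $\bu_2$ is Lipschitz, while its pressure $-\frac32\log R$ is unbounded. So, for maps that need not be injective, the H\"older continuity of the pressure assumed in \cite[Section 5]{CK} does not follow from minimality.
\end{remark}

\begin{remark}\label{cone}
For $\bw\in\A_2$ the map $x\mapsto(x,\overline{\bw(x)})$ is a Lagrangian disc in $\C^2$, and its area is the left side of (\ref{area}). For $\bu_2$ this disc lies on the cone over the curve $(\sqrt2e^{i\theta},e^{-2i\theta})$. Up to a unitary map, this is the $(1,2)$ cone of Schoen and Wolfson \cite{SW}. Thus (\ref{area}) is a case of the theorem of Gaia, Li and Orriols \cite{GLO}.
\end{remark}

\section{Instability of the coverings of higher degree}

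We finish by showing that the degree two cannot be increased in Theorems \ref{comp} and \ref{inc}.

\begin{theorem}\label{unstable}
Let $N\geq3$. Let $\bu$ be either $\bu_N$, with $H=0$, or the solution of Theorem \ref{radial}. For every $r\in(0,1)$ there is a smooth area-preserving diffeomorphism $\Psi$ of $B$, equal to the identity outside a compact subset of $\{0<|x|<r\}$, such that $E[\bu\circ\Psi]<E[\bu]$. It can be chosen arbitrarily close to the identity in $C^1$.
\end{theorem}

\noindent{\bf Proof.} Consider first $\bu_N$. Let $\varphi\in C^\infty_0(B\setminus\{0\},\C)$ satisfy $\det\na(\bu_N+\varphi)=1$. Then $\cof\na\bu_N:\na\varphi=-\det\na\varphi$. By (\ref{el}), (\ref{uN}) and the integration by parts (\ref{parts}), we have $E[\bu_N+\varphi]-E[\bu_N]=Q[\varphi]$, where
\begin{equation}\label{Q}
\begin{aligned}
Q[\varphi]&:=\int_B\Big(\frac12|\na\varphi|^2-p\det\na\varphi\Big)dx\\
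&=\pi\sum_n\int_{-\infty}^0\Big(|\dot\varphi_n|^2+n\Big(n-N+\frac1N\Big)|\varphi_n|^2\Big)d\tau .
\end{aligned}
\end{equation}
For a real $\eta\in C_0^\infty(-\infty,0)$, the vector field
$$
X:=\big(2\eta\cos2\theta-i(\eta+\dot\eta)\sin2\theta\big)e^{i\theta}
$$
is divergence free. Let $\Psi_\varepsilon$ be its flow. As $\varepsilon\to0$, the quotient $(\bu_N\circ\Psi_\varepsilon-\bu_N)/\varepsilon$ converges in $C^1$ to
$$
\phi:=\frac{2\eta-N(\eta+\dot\eta)}{2\sqrt N}\,e^{i(N+2)\theta}+\frac{2\eta+N(\eta+\dot\eta)}{2\sqrt N}\,e^{i(N-2)\theta}.
$$
Take $\eta=1$ on an interval of length $\ell$, with two transitions to zero whose shape is independent of $\ell$. Then
\begin{align*}
Q[\phi]&=\frac{\pi\ell(N^2-4)}{4N}\Big[\Big(2+\frac1N\Big)(N-2)+\Big(\frac1N-2\Big)(N+2)\Big]+O(1)\\
&=-\frac{3\pi(N^2-4)}{2N}\,\ell+O(1).
\end{align*}
This is negative for large $\ell$. We fix such an $\ell$. For every small $\varepsilon\neq0$, composition with $\Psi_\varepsilon$ strictly lowers the Dirichlet energy of $\bu_N$.

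Now let $\bu=\rho(R)e^{iN\theta}$ be either of the two maps in the statement. We have $\dot\rho/\rho=N\sigma\to1$ at the origin. Hence $\bu(\delta x)/(\sqrt N\rho(\delta))\to\bu_N$ in $C^1$ on the support of $X$ as $\delta\to0$. For small $\delta$, composition with $\Psi(x):=\delta\Psi_\varepsilon(x/\delta)$, extended by the identity, therefore strictly lowers the Dirichlet energy of $\bu$. Since $\Psi$ preserves area, the integral of $H(\det\na\bu)$ is unchanged. \qed

\end{document}
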